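\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dG}{\mathrm d\Gamma}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\dk}{\,\bar{\mathrm d}k}
\newcommand{\pp}{\boldsymbol p}
\newcommand{\rN}{\boldsymbol\rho_N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cG}{\mathcal G}
\newcommand{\cU}{\mathcal U}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\fc}{\mathfrak c}
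\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\sC}{\mathsf C}
\newcommand{\sD}{\mathsf D}
\newcommand{\sE}{\mathsf E}
\newcommand{\sG}{\mathsf G}
\newcommand{\sJ}{\mathsf J}
\newcommand{\sN}{\mathsf N}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\sR}{\mathsf R}
\newcommand{\sS}{\mathsf S}
\newcommand{\sU}{\mathsf U}
\newcommand{\sX}{\mathsf X}
\newcommand{\init}{\mathrm{in}}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\iip}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\wick}[1]{{:}\,#1\,{:}}
\newcommand{\step}[1]{\smallskip\noindent\textbf{\textit{#1.}}}

\title[From Schr\"odinger to Landau]{From Many-body Quantum Dynamics to the Landau Collision Operator and the Coulomb Logarithm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We identify the first effect of collisions in a three-dimensional gas of $N$ fermions with the exact Coulomb or Newton interaction, in the mean-field regime $h=N^{-1/3}$. For smooth mixed quasi-free initial states, and on a time interval independent of $N$, this effect has size $N^{-1}\log N$. It is given by the Landau--Fermi--Dirac collision operator, multiplied by the Coulomb logarithm $\log(1/\hbar)$, with the constant predicted by plasma physics. We use no cutoff, no noise and no closeness to equilibrium.

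\noindent We also prove, on every bounded time interval, a central limit theorem in which the fluctuations follow the linearized Vlasov--Poisson equation. Both results rest on a logarithmic bound for the number of excitations of the purified state.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\part{Introduction}

\section{Background}

\subsection{The Equations}
A gas of identical spinless fermions moves in $\R^3$ under the pair potential
\[
K(x)=\frac{\kappa}{|x|},\qquad \kappa\in\R .
\]
Its state is a density operator $\rN$ on the fermionic Fock space over $L^2(\R^3)$, with $N$ particles on average. It evolves by $i\hbar\,\partial_t\rN=[\mathsf H_N,\rN]$, where $\mathsf H_N$ acts on the $n$-particle sector as
\[
\mathsf H_N=\sum_{j=1}^n-\frac{\hbar^2}{2}\Delta_{x_j}+\frac1N\sum_{1\le i<j\le n}K(x_i-x_j).
\]
We observe the gas through its one-particle Wigner function $f_N(t,x,p)$, defined by
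\[
\int_{\R^6}\psi\,f_N(t)=\frac1N\Tr\big(\dG(\Op\psi)\,\rN(t)\big).
\]
Here $\Op$ is the Weyl quantization and $\dG$ is the second quantization.

Write $\{a,b\}=\nabla_pa\cdot\nabla_xb-\nabla_xa\cdot\nabla_pb$ and $\rho[a]=\int a\dd p$. To leading order, $f_N$ should solve the Vlasov--Poisson equation
\begin{equation}\label{eq:VP}
\partial_tf+\{H_t,f\}=0,\qquad H_t=\tfrac12|p|^2+V_t,\qquad V_t=K*\rho[f_t].
\end{equation}
This equation ignores collisions. Following Landau \cite{Landau,LP}, plasma physics restores them by adding to its right-hand side the term $N^{-1}\log(\lambda_{\max}/\lambda_{\min})\,Q_L(f)$, where, for fermions,
\begin{equation}\label{eq:Landau}
Q_L(f)=2\pi\kappa^2\,\nabla_p\cdot\int_{\R^3}\frac{\Pi(p-p_*)}{|p-p_*|}\big(F_*\nabla_pf-F\,\nabla_pf_*\big)\dd p_*,\qquad F=f(1-f).
\end{equation}
The matrix $\Pi(z)$ is the orthogonal projection onto $z^\perp$, and a star denotes evaluation at $(x,p_*)$. The factor $\log(\lambda_{\max}/\lambda_{\min})$ is the \emph{Coulomb logarithm}. In the physical derivation it is a divergent integral over impact parameters, which is cut at both ends by hand. Our goal is to obtain both the operator and the logarithm from $\mathsf H_N$.

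\subsection{The Scaling and the Coulomb Logarithm}
Throughout the paper,
\[
N=(2\pi\hbar)^{-3},\qquad \ell=\log(1/\hbar)=\tfrac13\log N+O(1).
\]
In this scaling $f\in[0,1]$ is an occupation number, and the Pauli principle is felt at leading order. The size of the gas is of order $1$ and the de Broglie length is of order $\hbar$. The classical distance of closest approach is of order $1/N$, which is much smaller. The predicted Coulomb logarithm is therefore $\ell$.

The predicted collision term has size $\ell/N\simeq\hbar^3\log(1/\hbar)$. It lies below the Wigner and exchange corrections, which have size $\hbar^2$. To see it, one has to follow the many-body dynamics with an error $o(N^{-1}\log N)$.

\subsection{State of the Art}

\subsubsection{The Mean-Field Limit for Fermions}
For regular potentials, the Vlasov equation was derived by Narnhofer and Sewell \cite{NS} and by Spohn \cite{Spohn}. Quantitative convergence to the Hartree--Fock dynamics was proved by Benedikter, Porta and Schlein \cite{BPS}. It was extended to mixed states in \cite{BJPSS} by purification in a doubled Fock space. For Coulomb forces and pure states, there is a result conditional on commutator bounds \cite{PRSS}.

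Our starting point is the work of Chong, Lafleche and Saffirio \cite{CLS}. They observed that the square root of a mixed state can be semiclassically smooth, and that this smoothness compensates for a singular force in the purified dynamics. They reached times of order one for potentials $|x|^{-a}$ with $a<1/2$, and times $t\ll\hbar^{1/2}$ for the Coulomb potential. Corrections to the mean-field limit are not considered there.

\subsubsection{Singular Forces in Classical Mechanics}
The same threshold $a<1/2$ appears in the duality method of Bresch, Duerinckx and Jabin \cite{BDJ}. Duerinckx and Jabin \cite{DJ} went beyond it and reached the planar Coulomb force. Nam and Nguyen \cite{NN} covered all $a<1$ in three dimensions in the presence of a vanishing noise. Both works gain regularity by integrating in time along the transport, as in velocity averaging \cite{GLPS}. The gain is at most half a derivative, which just fails for the three-dimensional Coulomb force. In our setting this borderline failure produces the Coulomb logarithm.

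\subsubsection{Fluctuations}
The central limit theorem around the Vlasov equation is due to Braun and Hepp \cite{BH} for smooth forces. It is proved in \cite{DJ} for the singular forces treated there. For bosons at fixed $\hbar$ we refer to \cite{BKS}. For fermions, Benedikter, Nam, Porta, Schlein and Seiringer \cite{BNPSS1,BNPSS2} described the excitations of the Fermi ball by almost bosonic particle--hole pairs, for regular potentials on the torus. A static logarithm, that of Gell-Mann and Brueckner, appears in the correlation energy of the electron gas \cite{CHN}.

\subsubsection{Collisional Corrections}
For regular potentials, the $1/N$ corrections to mean-field dynamics are studied in \cite{PPS,Due}. Closest to our question, Duerinckx and Saint-Raymond \cite{DSR} obtained the Lenard--Balescu correction for smooth potentials in a linearized setting near equilibrium. The Landau operator was obtained from short-range potentials as a consistency result in \cite{BoPS}, and from a truncated hierarchy in \cite{VW}. Quantum Boltzmann corrections near the Fermi ball are treated in \cite{CC}.

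We know of no earlier derivation, classical or quantum, of the nonlinear Landau operator and its logarithm from the many-body dynamics with the three-dimensional Coulomb potential.

\section{Functional Spaces}

\subsection{Semiclassical Spaces}
We write $\pp=-i\hbar\nabla$, $e_k=e^{ik\cdot x}$, $\dk=(2\pi)^{-3}\dd k$ and $\hat K(k)=4\pi\kappa|k|^{-2}$, so that $K=\int\hat K(k)e_k\dk$. The Schatten norms are denoted by $\|\cdot\|_r$, and the operator norm also by $\|\cdot\|$. Inner products are antilinear in the first argument. Constants in $\lesssim$ and $O(\cdot)$ may depend on the data, on the time horizon and on test functions. They do not depend on $\hbar$, on frequencies or on frequency cutoffs. We always take $\hbar$ small.

The Weyl quantization has kernel $\Op(a)(x,y)=N\int a(\frac{x+y}2,p)e^{ip\cdot(x-y)/\hbar}\dd p$. As in \cite{CLS}, we measure regularity with the quantum gradients
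\[
\nabla_xA=\tfrac i\hbar[\pp,A],\qquad \nabla_pA=\tfrac1{i\hbar}[x,A],
\]
whose symbols are the gradients of the symbol of $A$.

For $r\in\{1,2,\infty\}$, a family of operators belongs to $\cA^r$ if $\|\nabla^\alpha A\|_r\le C_\alpha N^{1/r}$ for all $\alpha\in\mathbb N^6$. It belongs to $\cA^\cS$ if its symbols form a bounded subset of the Schwartz space $\cS$. By Plancherel's formula, this means that $z^\beta A\in\cA^2$ for every monomial $z^\beta$ in $x$ and $\pp$. We write $A=O(\varepsilon)$ in one of these classes if $A/\varepsilon$ belongs to it. By the Leibniz rule, $\cA^\infty$ is an algebra in which $\cA^1$ and $\cA^2$ are ideals. Moreover, $J^{-1}\in\cA^\infty$ if $J\in\cA^\infty$ and $\|J-1\|\le\frac12$.

We use the following facts of the Weyl calculus \cite[Ch.~4 and 13]{Zworski}, \cite[Ch.~7--9]{DS}. Here $C_b^\infty$ consists of the functions that are bounded together with all their derivatives.
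\begin{enumerate}
\item[(W1)] $\Op(C_b^\infty)\subset\cA^\infty$ and $\cA^\cS\subset\cA^1\cap\cA^\infty$. For some $m$, $\|\Op a\|\le\|a\|_{L^\infty}+C\hbar\|a\|_{C^m}$. For $a\in\cS$ and $b\in C_b^\infty$, $\Tr(\Op a\Op b)=N\int ab$.
\item[(W2)] The Moyal expansion of a product holds to any order in $C_b^\infty$, and in $\cS$ if one factor lies in $\cS$. In particular, $\Op a\Op b=\Op(ab)+O(\hbar)$ and $\frac i\hbar[\Op a,\Op b]=\Op\{a,b\}+O(\hbar^2)$. The product is $O(\hbar^\infty)$ if the supports are disjoint.
\item[(W3)] If $a\in\cS$ is real and $\Phi$ is smooth near the closure of its range with $\Phi(0)=0$, then $\Phi(\Op a)=\Op(\Phi(a))+O(\hbar)$ in $\cA^\cS$.
\end{enumerate}
Since $e_k\Op(a)e_{-k}$ has symbol $a(x,p-\hbar k)$, exchange operators are explicit:
\begin{equation}\label{eq:exch}
\frac1N\int\hat K(k)\,e_k\Op(a)e_{-k}\dk=\hbar^2\Op\Sigma[a],\qquad\Sigma[a]=4\pi\kappa\int\frac{a(x,p_*)}{|p-p_*|^2}\dd p_* .
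\end{equation}
Both $a\mapsto\Sigma[a]$ and $a\mapsto K*\rho[a]$ are continuous from $\cS$ to $C_b^\infty$.

\subsection{The Doubled Fock Space}
Let $\cG$ be the fermionic Fock space over $L^2(\R^3)\oplus L^2(\R^3)$. We denote its two families of annihilation fields by $a_x$ and $c_x$, its vacuum by $\Omega$, and its number operator by $\cN$. We set
\[
\dG_l(O)=\iint O(x,y)\,a_x^*a_y,\qquad \dG_r(O)=\iint O(x,y)\,c_y^*c_x,\qquad b^*(\xi)=\iint\xi(x,y)\,a_x^*c_y^*,
\]
and $b(\xi)=b^*(\xi)^*$. The Hilbert--Schmidt operator $\xi$ is identified with its kernel in $L^2(\R^6)$. The anticommutation relations give
\begin{equation}\label{eq:CCR}
[b(\xi),b^*(\xi')]=\ip{\xi,\xi'}-\dG_l(\xi'\xi^*)-\dG_r(\xi^*\xi').
\end{equation}
For a kernel $Z(x_1,y_1,x_2,y_2)$ we define
\[
\sQ^*(Z)=\int Z\;a_{x_1}^*c_{y_1}^*a_{x_2}^*c_{y_2}^*,\qquad \sQ(Z)=\sQ^*(Z)^*,\qquad \sB(Z)=\int Z\;a_{x_1}^*c_{y_1}^*c_{y_2}a_{x_2},
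\]
and $\iip{Z',Z}=\ip{\sQ^*(Z')\Omega,\sQ^*(Z)\Omega}$.

For an operator $\mathsf T$ on $\cG$ and $n\geq1$, let $|\mathsf T|_n=\|\mathsf T\,\mathbf 1(\cN\le n)\|$. Consider a normal-ordered monomial with $i$ creation and $j$ annihilation operators, and view its kernel as an operator from the $j$ annihilated variables to the $i$ created ones. Then
\begin{equation}\label{eq:basic}
|\mathsf T|_n\le C_{ij}\,\|\text{kernel}\|\;n^{(i+j)/2}.
\end{equation}
Every operator that we estimate in this way changes $\cN$ by a bounded amount. Hence, if $P$ is a polynomial with nonnegative coefficients, the bound $|\mathsf T|_n\le P(n)$ implies $\|\mathsf T\Psi\|\lesssim\|P(\cN+1)\Psi\|$ and $|\ip{\Psi,\mathsf T\Psi}|\lesssim\ip{\Psi,P(\cN+1)\Psi}$.

\section{Main Results}

\subsection{The Landau Correction}
Fix a real function $g\in C_c^\infty(\R^6)$ with $\sup|g|<1$ and $\int g^2=1$. Set
\begin{equation}\label{eq:data}
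v^\init=\Op g,\qquad\omega^\init=(v^\init)^2,\qquad f^\init=g^2 .
\end{equation}
By (W1), $0\le\omega^\init<1$ and $\Tr\omega^\init=N$. The initial state $\rN(0)$ is the gauge-invariant quasi-free state with one-particle density $\omega^\init$.

For both signs of $\kappa$, Equation \eqref{eq:VP} has a unique global smooth solution $f$ with datum $f^\init$, and its support stays bounded on bounded time intervals \cite{Pfa,Sch}. We denote the linearized operator by
\[
\cL_t\delta=\{H_t,\delta\}+\{K*\rho[\delta],f_t\},
\]
and we define two correctors by
\begin{align}
(\partial_t+\cL_t)f_2&=-\frac1{24}\nabla^3V_t:\nabla_p^3f+\{\Sigma[f],f\},& f_2(0)&=f_2^\init,\label{eq:f2}\\
(\partial_t+\cL_t)f_L&=Q_L(f),& f_L(0)&=0.\label{eq:fL}
\end{align}
Here $f_2^\init=-\frac14\sum_{i,j}(\partial_{x_ix_j}g\,\partial_{p_ip_j}g-\partial_{x_ip_j}g\,\partial_{p_ix_j}g)$ is the coefficient of $\hbar^2$ in the symbol of $\omega^\init$. These linear equations are solved by iteration along the characteristics of $H_t$. Their solutions are smooth, independent of $\hbar$, and supported in $\supp f_t$.

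\begin{theorem}[Landau correction and Coulomb logarithm]\label{thm:Landau}
Let $\kappa\in\R$ and let the initial state be given by \eqref{eq:data}. There is $T_0>0$, depending only on $g$ and $\kappa$, with the following property. For every $\psi\in C_b^\infty(\R^6)$ there is $C$ such that, for all small $\hbar$ and all $t\in[0,T_0]$,
\[
\left|\int_{\R^6}\psi\,\Big(f_N-f-\hbar^2f_2-\frac{\log(1/\hbar)}{N}\,f_L\Big)(t)\right|\le C\,\frac{(\log(1/\hbar))^{2/3}}{N}.
\]
\end{theorem}

\begin{remark}
The function $f_2$ is the coefficient obtained by formally expanding the Hartree--Fock equation in $\hbar$. The function $f_L$ is the first-order effect of adding $\frac\ell NQ_L(f)$ to \eqref{eq:VP}. Thus the reversible many-body dynamics agrees with the Vlasov--Poisson--Landau equation to first order in the collision frequency.
\end{remark}

\begin{remark}
The logarithmic term is present whenever $\kappa\neq0$, because $f_L(t)=t\,Q_L(f^\init)+O(t^2)$. Indeed, by the $H$-theorem, $Q_L(f^\init)=0$ would force $\log(f^\init/(1-f^\init))$ to be quadratic in $p$ on $\{f^\init>0\}$. This is impossible for a continuous function with compact support.
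\end{remark}

\begin{remark}
The time $T_0$ is chosen so that the mean field cannot refocus two particles that have just collided. We do not know whether the expansion survives such a refocusing. The theorem also does not reach the relaxation time $N/\log N$, on which the Landau term would have an effect of order one.
\end{remark}

\subsection{Gaussian Fluctuations}
For real $\psi\in C_b^\infty$, consider the fluctuation observable
\[
Y_t(\psi)=N^{-1/2}\Big(e^{it\mathsf H_N/\hbar}\,\dG(\Op\psi)\,e^{-it\mathsf H_N/\hbar}-N\int\psi f_t\Big).
\]
Let $\psi^{(t)}$ be the value at $s=0$ of the solution of the adjoint linearized equation
\begin{equation}\label{eq:adj0}
\partial_s\varphi+\{H_s,\varphi\}+K*\rho[\{\varphi,f_s\}]=0,\qquad\varphi_t=\psi .
\end{equation}

\begin{theorem}[Central limit theorem]\label{thm:CLT}
For the same initial states, for all times $t_1,\dots,t_j\ge0$ and all real $\psi_1,\dots,\psi_j\in C_b^\infty$,
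\[
\Tr\Big(\rN(0)\,e^{iY_{t_1}(\psi_1)}\cdots e^{iY_{t_j}(\psi_j)}\Big)=\exp\Big(-\frac12\int f^\init(1-f^\init)\Big(\sum_{i=1}^j\psi_i^{(t_i)}\Big)^2\Big)+O(N^{-1/6}).
\]
\end{theorem}

The limit is the characteristic function of the Gaussian solution of $(\partial_t+\cL_t)\delta=0$ whose initial value is a white noise of intensity $f^\init(1-f^\init)$. There is no restriction on the times here.

\section{The Strategy and the General Result}

\subsection{Purification and the Bogoliubov Transformation}
We follow \cite{BJPSS,CLS}, except that the reference state moves in the Vlasov potential. Let $U_{t,s}$ solve $i\hbar\,\partial_tU_{t,s}=H_tU_{t,s}$ with $U_{s,s}=1$, where $H_t$ now stands for $\frac12\pp^2+V_t$. Set
\[
v_t=U_{t,0}v^\init U_{t,0}^*,\qquad\omega_t=v_t^2,\qquad u_t=\sqrt{1-\omega_t},\qquad\theta_t=\arcsin v_t .
\]
The unitary $\sR_t=\exp(b^*(\theta_t)-b(\theta_t))$ rotates the fields. With $(ua)_x=\int u(x,y)a_y\dd y$, and similarly for $c^*$,
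\[
\sR^*a\,\sR=ua+vc^*,\qquad\sR^*c^*\sR=-va+uc^* .
\]
Consequently $\sR^*\dG_l(O)\sR=\Tr(O\omega)+\sX(O)$ and $\sR^*\dG_r(O)\sR=\Tr(O\omega)+\sX_r(O)$, where
\begin{equation}\label{eq:X}
\begin{aligned}
\sX(O)&=\dG_l(uOu)-\dG_r(vOv)+b^*(uOv)+b(uO^*v),\\
\sX_r(O)&=\dG_r(uOu)-\dG_l(vOv)+b^*(vOu)+b(vO^*u).
\end{aligned}
\end{equation}
In particular $|\sX(O)|_n\lesssim\sqrt N\,\|O\|\,n$. If colons denote normal ordering in $a$ and $c$, Wick's theorem gives
\begin{equation}\label{eq:Wick}
\sX(A)\sX(B)=\wick{\sX(A)\sX(B)}+\Tr\big(A(1-\omega)B\omega\big)+\sX\big(A(1-\omega)B-B\omega A\big).
\end{equation}

Let $\mathsf H_l$ and $\mathsf H_r$ be the Hamiltonian $\mathsf H_N$ written in the fields $a$ and $c$ respectively. The fluctuation dynamics is
\[
\sU_t=\sR_t^*\,e^{-it(\mathsf H_l-\mathsf H_r)/\hbar}\,\sR_0 .
\]
On observables in the fields $a$, the vector $\sR_0\Omega$ defines the quasi-free state with density $\omega^\init$. The operator $\mathsf H_r$ commutes with these observables. Therefore
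\begin{equation}\label{eq:repr}
N\int\psi f_N(t)=\Tr(\omega_t\Op\psi)+\ip{\sU_t\Omega,\sX_t(\Op\psi)\,\sU_t\Omega}.
\end{equation}

\subsection{The General Result}
We call a family of unit vectors $\Psi^\init$ \emph{admissible} if it lies in the domain $\cD$ of Appendix~\ref{app} and $\|\cN^r\Psi^\init\|\le C_r$ for every $r$. The vacuum is admissible.

\begin{theorem}[Logarithmic number of excitations]\label{thm:N}
For every $T>0$, every $r\in\mathbb N$ and every admissible $\Psi^\init$,
\[
\sup_{t\in[0,T]}\|\cN^r\sU_t\Psi^\init\|\lesssim\ell^{\,r}.
\]
\end{theorem}

\subsection{The Strategy}
The generator of $\sU_t$ creates two particle--hole pairs at a time, with a kernel $q$ that carries a prefactor $1/\hbar$. The key idea of \cite{CLS} is that $q$ contains commutators of the potential with $u$ and $v$, and that the smoothness of these square roots cancels the prefactor. This gives $\|q\|_2\lesssim1$ when the force is locally square integrable. For the Coulomb force it only gives $\|q\|_2\lesssim\hbar^{-1/2}$.

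We apply the same commutator structure to the correlation between $q$ at two different times. It decays like $1/(\hbar+|t-s|)$, so the time integral of $q$ has norm $O(\sqrt\ell)$. The leading part of this correlation is the Landau operator. These one-particle estimates occupy Part~2.

In Part~3 we subtract from $\cN$ the operator built on the time-integrated kernel, and we run a Gr\"onwall argument for the result. Correcting the dynamics by a correlation kernel is an idea from the theory of Bose gases \cite{GMM,BOS}. Treating $b$ as almost bosonic comes from \cite{BNPSS1,BNPSS2}. The cubic terms have size $N^{-1/2}\hbar^{-1}\simeq\hbar^{1/2}$, as in \cite{CLS}, so they are harmless for states with few excitations. Finally, we test the dynamics against solutions of the adjoint equation \eqref{eq:adj0}.

\part{Semiclassical Estimates}

In this part and the next, all times lie in a fixed interval $[0,T]$.

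\section{Propagation of Regularity}

Let $g_t$ be the function $g$ transported by the flow of $H_t$, so that $f_t=g_t^2$. Let $\omega_2$ solve
\[
\partial_t\omega_2+\{H_t,\omega_2\}=-\tfrac1{24}\nabla^3V_t:\nabla_p^3f,\qquad\omega_2(0)=f_2^\init .
\]

\begin{lem}\label{lem:reg}
Let $U=U_{t,s}$ and $\tau=t-s$.
\begin{enumerate}
\item[(i)] Conjugation by $U$, $U^*$ or $e_k$ preserves each $\cA^r$, uniformly in $k$. Conjugation by $U$ or $U^*$ preserves $\cA^\cS$.
\item[(ii)] $U^*xU=x+\tau\pp+\tau^2R$ and $U^*\pp U=\pp+\tau R'$, with $R,R'\in\cA^\infty$.
\item[(iii)] In $\cA^\cS$ we have $v_t=\Op g_t+O(\hbar^2)$, $1-u_t=\Op(1-\sqrt{1-g_t^2})+O(\hbar)$ and $\omega_t=\Op(f_t+\hbar^2\omega_2)+O(\hbar^4)$.
\end{enumerate}
\end{lem}

\begin{proof}
Conjugation by $e_k$ commutes with the quantum gradients, which proves the claim for $e_k$. For $U$ we argue as in \cite{CLS}. The identity
\[
[e_k,A]=-\hbar\int_0^1e_{\sigma k}(k\cdot\n_{}\!\nabla_pA)\,e_{(1-\sigma)k}\dd\sigma
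\]
and the fact that $|k|^j\hat V_t\in L^1$ for all $j\geq0$ give $\|[\partial^\beta V_t,A]\|_r\lesssim\hbar\|\nabla_pA\|_r$. The operator $A_t=UAU^*$ solves $\partial_tA_t+\frac i\hbar[H_t,A_t]=0$. Hence $\nabla^\alpha A_t$ solves the same equation with a source. This source consists of gradients of order $|\alpha|$ of $A_t$, and of terms $\hbar^{-1}[\partial^\beta V_t,\nabla^{\alpha'}A_t]$ with $|\alpha'|<|\alpha|$. Duhamel's formula and Gr\"onwall's lemma show that $\cA^r$ is preserved.

Heisenberg's equations give $U^*\pp U=\pp-\int_s^tU_{\sigma,s}^*\nabla V_\sigma U_{\sigma,s}\dd\sigma$, and (ii) follows by one more integration. By (ii), $U^*z^\beta U$ is a polynomial in $x$ and $\pp$ with coefficients in $\cA^\infty$. So for $A\in\cA^\cS$ we have $z^\beta UAU^*=U(U^*z^\beta U)AU^*\in\cA^2$. This completes (i).

By (W2), for $a\in\cS$,
\[
\tfrac i\hbar[H_t,\Op a]=\Op\big(\{H_t,a\}+\tfrac{\hbar^2}{24}\nabla^3V_t:\nabla_p^3a\big)+O(\hbar^4)\quad\text{in }\cA^\cS .
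\]
Duhamel's formula and (i) now give the expansions of $v_t$ and $\omega_t$. The expansion of $u_t$ follows in the same way from (W3) at time $0$.
\end{proof}

\begin{lem}\label{lem:decay}
There is $T_*\in(0,1]$, depending only on $g$, $\kappa$ and $T$, such that the following holds for $U=U_{t,s}$ and $\tau=t-s$ with $|\tau|\le T_*$.
\begin{enumerate}
\item[(i)] For $k'\neq0$, the operator $E=U^*e_{k'}U$ satisfies $\frac{k'}{|k'|}\cdot\nabla_pE=i\tau|k'|JE$, with $J\in\cA^\infty$ and $\|J-1\|\le\frac12$.
\item[(ii)] For $A\in\cA^1$, $A'\in\cA^\infty$ and every $m$,
\[
N^{-1}\big|\ip{A'e_{k'},\,UAe_kU^*}\big|\lesssim\Theta^{-m},\qquad\Theta=1+|k-k'|+|\tau||k'|.
\]
\end{enumerate}
\end{lem}

\begin{proof}
Let $X=U^*xU$, so that $E=e^{ik'\cdot X}$. For each quantum gradient,
\[
\nabla E=i\int_0^1e^{i\sigma k'\cdot X}\,\nabla(k'\cdot X)\,e^{i(1-\sigma)k'\cdot X}\dd\sigma .
\]
By Lemma~\ref{lem:reg}(i), conjugation by $e^{i\sigma k'\cdot X}=U^*e_{\sigma k'}U$ preserves $\cA^\infty$. So Lemma~\ref{lem:reg}(ii) gives, for every unit vector $\epsilon$,
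\[
\epsilon\cdot\nabla_pE=i\big(\tau\,\epsilon\cdot k'+\tau^2|k'|R_1\big)E,\qquad\epsilon\cdot\nabla_xE=i\big(\epsilon\cdot k'+\tau^2|k'|R_2\big)E .
\]
Here $R_1,R_2\in\cA^\infty$ have norm at most some $C_0\geq1$. Take $T_*=1/(2C_0)$. Then (i) follows.

The inner product in (ii) equals $\Tr(PY)$, with $P=(U^*A'^*U)A\in\cA^1$ and $Y=e_kE^*$. Let $\lambda=\max(|k-k'|,|\tau||k'|)$. If $\lambda=|\tau||k'|$, let $\partial$ be $\nabla_p$ in the direction of $k'$. Otherwise, let $\partial$ be $\nabla_x$ in the direction of $k-k'$. In both cases the formulas above, applied to $-k'$, give $\partial Y=\pm i\lambda JY$ with $J\in\cA^\infty$ and $\|J-1\|\le\frac12$. The trace of a quantum gradient vanishes, so
\[
|\Tr(PY)|=\lambda^{-1}\big|\Tr\big(\partial(PJ^{-1})\,Y\big)\big| .
\]
Since $\partial(PJ^{-1})\in\cA^1$, we can repeat this $m$ times. For $\lambda\le1$ we use $\|P\|_1\lesssim N$ directly.
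\end{proof}

From now on, $T_0$ is the value of $T_*$ for $T=1$.

\section{Two-Pair Kernels}

\subsection{Norms of Kernels}
We call the four variables of a kernel $Z(x_1,y_1,x_2,y_2)$ its \emph{legs}. Each splitting of the legs into two nonempty groups turns $Z$ into an operator. We denote by $\|Z\|_\flat$ the operator norm for the splitting $\{x_1,y_1\}\,|\,\{x_2,y_2\}$. The other two splittings into two pairs are called \emph{mixed}. We say that $Z$ is \emph{thin} if
\begin{itemize}
\item $\|Z\|_2\lesssim\hbar^{-1/2}$ and $\|Z\|_\flat\lesssim1$;
\item the two mixed splittings have norm $\lesssim\hbar$;
\item the four splittings that isolate one leg have norm $\lesssim\hbar^{1/2}$.
\end{itemize}
Let $\cU_{t,s}$ act by $\xi\mapsto U_{t,s}\xi U_{t,s}^*$ on each of the pairs $(x_1,y_1)$ and $(x_2,y_2)$. It acts unitarily on each leg, so it preserves all these norms.

Fix a smooth radial function $\eta$ with $0\le\eta\le1$, equal to $1$ for $|k|\le1$ and to $0$ for $|k|\ge2$. Put $\eta_\lambda=\eta(\cdot/\lambda)$. A \emph{standard cutoff} is a function $w$ of the form $1$, $\eta_\lambda$, $1-\eta_\lambda$ or $\eta_\lambda-\eta_{\lambda'}$. For such $w$, the potential $K_w=\int w\hat Ke_k\dk$ satisfies $|K_w(x)|\lesssim|x|^{-1}$.

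\begin{lem}\label{lem:graph}
Let $w$ be a standard cutoff. Let each of $A_1,B_1,A_2,B_2$ be the identity or an element of $\cA^\cS$, and let
\[
Z=\frac1{N\hbar}\iint K_w(x-y)\,A_1(x_1,x)B_1(x,y_1)\,A_2(x_2,y)B_2(y,y_2)\dd x\dd y .
\]
If one of the four operators lies in $\cA^\cS$, the mixed splittings have norm $\lesssim\hbar$. If $A_2$ or $B_2$ lies in $\cA^\cS$, the splittings that isolate $x_1$ or $y_1$ have norm $\lesssim\hbar^{1/2}$.
\end{lem}

\begin{proof}
In a mixed splitting, $N\hbar Z$ is the multiplication by $K_w(x-y)$, composed on each side with a tensor product of two of the four operators or of their transposes. For $B\in\cA^\cS$, Hardy's inequality gives $\|K_w(x-y)(B\otimes1)\|\lesssim\|\nabla\circ B\|\lesssim\hbar^{-1}$. Since $N\hbar^2\simeq\hbar^{-1}$, the first claim follows.

For the second claim, say that $B_2\in\cA^\cS$. Then $\|B_2(y,\cdot)\|_{L^2}^2\lesssim N(1+|y|)^{-4}$. Pair $N\hbar Z$ with a unit function $\phi$ of the isolated leg and a unit function $G$ of the other three legs. After letting the three other operators act on $\phi$ and $G$, the result is at most
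\[
\iint|K_w(x-y)|\,|\phi'(x)|\,\|B_2(y,\cdot)\|_{L^2}\|G'(x,y,\cdot)\|_{L^2}\dd x\dd y,
\]
where $\phi'$ and $G'$ have norms $\lesssim1$. By the Cauchy--Schwarz inequality and $\sup_x\int|x-y|^{-2}(1+|y|)^{-4}\dd y<\infty$, this is $\lesssim\sqrt N$. Finally, $\sqrt N/(N\hbar)\simeq\hbar^{1/2}$.
\end{proof}

\subsection{The Commutator Structure}
A \emph{vertex} is a finite sum $\xi(k)=\sum_iA_ie_kB_i$. Here each of $A_i$ and $B_i$ is the identity or lies in $\cA^\cS$, and they are not both the identity. The vertex is \emph{neutral} if $\xi(0)=0$. Its \emph{amplitude} $\xi(k)e_{-k}$ lies in $\cA^1\cap\cA^\infty$, uniformly in $k$. Since
\begin{equation}\label{eq:dk}
\partial_k(e_kBe_{-k})=-\hbar\,e_k(\nabla_pB)e_{-k},
\end{equation}
each derivative of the amplitude in $k$ gains a factor $\hbar$. In particular, the amplitude of a neutral vertex is $O(\min(\hbar|k|,1))$ in $\cA^1\cap\cA^\infty$.

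A \emph{two-pair kernel} is a kernel of the form
\[
Z[w]=\frac1{N\hbar}\int w(k)\hat K(k)\,\xi(k)\otimes\zeta(-k)\dk ,
\]
where $\xi$ is a neutral vertex, $\zeta$ is a vertex and $|w|\le1$. We set
\[
\beta(k)=|k|^{-2}\min(|k|,\hbar^{-1}).
\]
The two examples that matter are the following, where $O\in\cA^\cS$:
\begin{align}
q[w]&=\frac1{N\hbar}\int w\hat K\;(ue_kv-ve_ku)\otimes\tfrac12(ue_{-k}v+ve_{-k}u)\dk,\label{eq:q}\\
\fc[w]&=\frac1{N\hbar}\int w\hat K\;(iu[e_k,O]v)\otimes(ue_{-k}v)\dk.\label{eq:c}
\end{align}
The first vertex of $q$ is neutral because $uv=vu$. This is the commutator structure exploited in \cite{BJPSS,CLS}. We write $q=q[1]$.

\begin{lem}\label{lem:two}
Let $Z_s[w]$ be a time-dependent two-pair kernel, with vertices bounded uniformly in $s$. Then
\[
\|Z_s[w]\|_2^2\lesssim\int|w|^2\beta^2,\qquad\|Z_s[w]\|_\flat\lesssim\sup|w|\beta,
\]
and $Z_s[w]$ is thin if $w$ is a standard cutoff. Moreover, for every interval $I\subset[0,T]$,
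\begin{equation}\label{eq:int}
\Big\|\int_I\cU_{0,s}Z_s[w]\dd s\Big\|_2^2\lesssim|I|\int|w|^2\beta^2\min\big(|I|,|k|^{-1}\big)\dd k\lesssim|I|\log\Big(2+\frac{|I|}\hbar\Big).
\end{equation}
\end{lem}

\begin{proof}
Let $|\tau|=|s'-s|\le T_*$. Lemma~\ref{lem:decay}(ii), applied to both factors, gives
\[
\big|\ip{Z_{s'}[w],\cU_{s',s}Z_s[w]}\big|\lesssim\iint|w\beta|(k)\,|w\beta|(k')\,\Theta^{-m}\dd k\dd k'\lesssim\int\frac{|w|^2\beta^2}{(1+|\tau||k|)^2}\dd k .
\]
The second inequality uses $2ab\le a^2+b^2$ and $\Theta\simeq1+|k-k'|+|\tau||k|$. Taking $\tau=0$ gives the bound on $\|Z_s[w]\|_2$. Integrating in $s$ and $s'$ gives the first inequality in \eqref{eq:int} when $|I|\le T_*$. A longer interval is cut into a bounded number of pieces. The second inequality in \eqref{eq:int} is a computation in polar coordinates.

At $\tau=0$, Lemma~\ref{lem:decay}(ii) and Schur's test show that the two families $N^{-1/2}\zeta(-k)$ and $N^{-1/2}\xi(k)/\min(\hbar|k|,1)$ have Gram operators that are bounded on $L^2(\dd k)$. This gives the bound on $\|Z_s[w]\|_\flat$.

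It remains to check thinness. We have $\int\beta^2\simeq\hbar^{-1}$. For $\|\cdot\|_\flat\lesssim1$, bound the part $|k|\le1$ by its $L^2$ norm and the part $|k|>1$ by $\sup\beta\le1$. The remaining splittings are covered by Lemma~\ref{lem:graph}.
\end{proof}

We fix $\Lambda=\hbar^{-5/2}$ and let $L\in[1,\ell]$ be a parameter. A \emph{corrector} is a kernel
\[
S=\int_I\cU_{t,s}Z_s[\eta_\Lambda-\eta_L]\dd s,\qquad I\subset[0,T].
\]

\begin{lem}\label{lem:corr}
A corrector is thin, and it satisfies
\[
\|S\|_2\lesssim\sqrt\ell,\qquad\|S\|_\flat\lesssim L^{-1},\qquad\|\ip{\pp}S\|_2\lesssim\hbar^{-5/8},
\]
where $\ip{\pp}=(1+\pp^2)^{1/2}$ acts on any one of the legs.
\end{lem}

\begin{proof}
Only the last bound does not follow at once from Lemma~\ref{lem:two}. Split $S=\sum S_\lambda$ according to $\lambda\le|k|<2\lambda$, with $\lambda$ dyadic and $1\le\lambda\lesssim\Lambda$. By \eqref{eq:int}, $\|S_\lambda\|_2\lesssim(1+\hbar\lambda)^{-1}$.

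Since $\pp\,e_k=e_k(\pp+\hbar k)$, multiplying a vertex by $\pp$ on either side gives a vertex plus $\hbar k$ times a vertex. The first of the two is neutral if the original vertex was. Hence the weight $\ip\pp^2$ multiplies the bounds on the amplitudes by at most $C(1+\hbar\lambda)^2$. By Lemma~\ref{lem:reg}(ii), $\ip\pp^2U\ip\pp^{-2}$ is bounded. The proof of the $L^2$ bound in Lemma~\ref{lem:two} therefore gives
\[
\|\ip\pp^2S_\lambda\|_2\lesssim(1+\hbar\lambda)^2\Big(\int_{|k|\simeq\lambda}\beta^2\Big)^{1/2}\lesssim(1+\hbar\lambda)\,\lambda^{1/2}.
\]
By the Cauchy--Schwarz inequality, $\|\ip\pp S_\lambda\|_2\lesssim\lambda^{1/4}$. The sum over $\lambda$ is $\lesssim\Lambda^{1/4}=\hbar^{-5/8}$.
\end{proof}

\section{The Coulomb Logarithm}

\begin{prop}\label{prop:log}
Let $t\le T_0$, and let $\varphi$ be a smooth real function on $[0,t]\times\R^6$ with compact support. Let $\fc_s$ be the kernel \eqref{eq:c} at time $s$, with $O=\Op\varphi_s$ and $w=\eta_\Lambda-\eta_L$. Then
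\[
2\im\iint_{0<s<s'<t}\iip{\fc_{s'},\cU_{s',s}q_s}\dd s\dd s'=\ell\int_0^t\!\!\int_{\R^6}\varphi_s\,Q_L(f_s)\dd s+O\big((\log\ell)^2\big).
\]
\end{prop}

\begin{proof}
Write $\tau=s'-s$ and $U=U_{s',s}$. Let $\xi,\zeta$ be the vertices of $q_s$, with frequency $k$, and let $\xi',\zeta'$ be those of $\fc_{s'}$, with frequency $k'$. By \eqref{eq:CCR},
\[
\iip{\xi_1'\otimes\xi_2',\xi_1\otimes\xi_2}=\ip{\xi_1',\xi_1}\ip{\xi_2',\xi_2}+\ip{\xi_1',\xi_2}\ip{\xi_2',\xi_1}-\Tr(\xi_1'^*\xi_1\xi_2'^*\xi_2)-\Tr(\xi_1'^*\xi_2\xi_2'^*\xi_1).
\]
We call the first two terms \emph{direct} and the last two \emph{exchange} terms.

\step{1. Reduction of the direct terms to free transport}
In the second direct term, change $k$ into $-k$. Each direct term is then an integral over $(k,k')$ of a product of two inner products as in Lemma~\ref{lem:decay}(ii). One is taken at $(k,k')$ and the other at $(-k,-k')$. The integrand is $\lesssim\beta(k)\beta(k')\Theta^{-m}$. After integration in $s$ and $s'$, the regions $|k'|\ge\hbar^{-1}$ and $|k-k'|\ge|k'|/2$ contribute $O(1)$.

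Consider the remaining region, where $|k|\simeq|k'|$ and $1\le|k'|\le\hbar^{-1}$. Put
\[
\nu=g_{s'}\sqrt{1-g_{s'}^2},\qquad j=\frac{\nabla_pg_{s'}}{\sqrt{1-g_{s'}^2}},\qquad\text{so that}\quad\nu^2=F,\quad2\nu j=\nabla_pf .
\]
We use Lemma~\ref{lem:reg}(iii), Formula \eqref{eq:dk} and (W2). The amplitudes of $\zeta$ and $\zeta'$ are $\Op\nu$. The amplitudes of $\xi(k)/\hbar$ and $\xi'(k')/\hbar$ are $\Op(-k\cdot j)$ and $\Op(-i\nu\,k'\cdot\nabla_p\varphi_{s'})$. In each case the relative error is $O(\hbar|k'|+\tau)$ in $\cA^1\cap\cA^\infty$.

For $a,a'\in\cS$, Lemma~\ref{lem:reg} gives $U^*\Op(a')U=\Op(a')+O(\tau)$ in $\cA^\cS$. It also gives $\|U^*e_{k'}U-e^{ik'\cdot(x+\tau\pp)}\|\lesssim\tau^2|k'|$. Moreover, $e_ke^{-ik'\cdot(x+\tau\pp)}$ equals $\Op(e^{i(k-k')\cdot x-i\tau k'\cdot p})$ up to a phase of size $O(\hbar\tau|k||k'|)$. Hence
\[
\frac1N\ip{\Op(a')e_{k'},U\Op(a)e_kU^*}=\int\overline{a'}\,a\,e^{i(k-k')\cdot x-i\tau k'\cdot p}\dd x\dd p+O\big(\hbar+\tau+\tau^2|k'|+\hbar\tau|k'|^2\big).
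\]
We also replace $\hat K(k)k$ by $\hat K(k')k'$, with relative error $O(|k-k'|/|k'|)$.

All these relative errors are $\lesssim(\hbar|k'|+|k'|^{-1})\Theta^2$. When we make the replacement in one of the two inner products, the other one is still $O(\Theta^{-m})$, whether or not it has already been replaced. After integration in $k$ and $\tau$, the total error is therefore
\[
\lesssim\int_{1\le|k'|\le1/\hbar}|k'|^{-3}\big(\hbar|k'|+|k'|^{-1}\big)\dd k'\lesssim1 .
\]

\step{2. Evaluation of the direct terms}
In the resulting expression we extend the $k$-integral to $\R^3$, at a cost $O(1)$. This integral then identifies the position variables of the two factors. Rename $k'$ as $k$. The products of symbols in the two direct terms are
\[
-\tfrac i2(k\cdot\nabla_p\varphi)(k\cdot\nabla_pf)F_*\qquad\text{and}\qquad\tfrac i2(k\cdot\nabla_p\varphi)\,F\,(k\cdot\nabla_pf_*).
\]
So twice the imaginary part of their sum is
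\[
-\int_0^t\!\dd s'\!\int_0^{s'}\!\dd\tau\!\int_{|k|\le1/\hbar}\!\!w\hat K^2\dk\int(k\cdot\nabla_p\varphi)\;k\cdot(F_*\nabla_pf-F\nabla_pf_*)\cos\big(\tau k\cdot(p-p_*)\big)\dd x\dd p\dd p_* .
\]
The innermost integral is $O(|k|^2(1+\tau|k|)^{-3})$. Extending the $\tau$-integral to $(0,\infty)$ thus costs at most $C\int_0^t\int_1^\infty r^{-1}(1+s'r)^{-2}\dd r\dd s'=O(1)$. The extension turns the cosine into $\pi\delta(k\cdot(p-p_*))$. For $z\neq0$, polar coordinates in the plane $z^\perp$ give
\[
\int_{|k|\le1/\hbar}w\hat K^2\,\delta(k\cdot z)\,k\otimes k\dk=2\kappa^2\,\frac{\Pi(z)}{|z|}\int_0^{1/\hbar}w(r)\frac{\dd r}r=2\kappa^2\,\frac{\Pi(z)}{|z|}\big(\ell+O(\log\ell)\big).
\]
After an integration by parts in $p$, the direct terms give $\ell\int_0^t\int\varphi\,Q_L(f)+O(\log\ell)$.

\step{3. Exchange terms: high frequencies and short times}
Each exchange term is an $L^2$ inner product of $\cU_{0,s'}\fc_{s'}$ with $\cU_{0,s}q_s$, after a permutation of the legs of the latter. By \eqref{eq:int}, its integral over a square $I\times I'$ of side $\delta$ is $\lesssim\delta\log(2+\delta/\hbar)$.

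A triangle $\{s<s'\}$ over an interval consists of one square and of the two triangles over the halves of that interval. We iterate this decomposition until the side is at most $\hbar$. On the remaining triangles we use $\|\fc\|_2\|q\|_2\lesssim\hbar^{-1}$, so together they contribute $O(1)$.

Let $\mu=\ell^2$, and split both kernels with the cutoff $\eta_{\mu/\hbar}$. For the part of a kernel with $|k|\geq\mu/\hbar$, the first bound in \eqref{eq:int} is $\lesssim|I|\mu^{-2}$. There are $O(\ell)$ generations of squares. So the terms that contain such a part contribute $\lesssim\ell\cdot\sqrt\ell\,\mu^{-1}+1\lesssim1$. We may now assume that $|k|,|k'|\le2\mu/\hbar$.

Let $\tau_0=\hbar\ell^6$. Divide $[0,t]$ into equal intervals of length comparable to $\tau_0$, with a single interval if $t\le\tau_0$. Consider the pairs $(s,s')$ that lie in the same interval or in adjacent intervals. They are covered by $O(\log\ell)$ generations of squares, and each generation contributes $O(\log\ell)$. Their total contribution is $O((\log\ell)^2)$. All other pairs satisfy $\tau\gtrsim\tau_0$.

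\step{4. Exchange terms: longer times}
Use a smooth dyadic partition $|k|\simeq\lambda$, $|k'|\simeq\lambda'$ with $1\le\lambda,\lambda'\lesssim\mu/\hbar$. The piece $\lambda=1$ includes the unit ball. Each exchange term contains a single trace, so one dyadic piece is $\lesssim N^{-1}\lambda^2\lambda'^2$. For $\lambda=1$ this is $\lesssim\hbar\mu^2$.

For $\lambda>1$, let $E=U^*e_{k'}U$. Let $A_k,B_k$ be the amplitudes of the two vertices of $q_s$, in the order in which they occur. Let $A',B'$ be those of $\fc_{s'}$, conjugated back to time $s$. The trace is
\[
\Tr\big(E^*A'^*A_ke_kEB'^*B_ke_{-k}\big)=\Tr\big(P_k\,e_kEe_{-k}\big),\qquad P_k=(e_kB'^*B_ke_{-k})\,E^*A'^*A_k .
\]
By \eqref{eq:dk} and Lemma~\ref{lem:decay}(i),
\[
\tfrac{k'}{|k'|}\cdot\partial_k\,(e_kEe_{-k})=-i\hbar\tau|k'|\,(e_kJe_{-k})(e_kEe_{-k}).
\]
We integrate by parts twice in $k$. A derivative of the cutoffs, of $\hat K$, of $P_k$ or of $e_kJ^{-1}e_{-k}$ costs at most a factor $C\mu/\lambda$, because $\hbar\lesssim\mu/\lambda$. The piece is therefore
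\[
\lesssim N^{-1}\lambda^2\lambda'^2\Big(\frac{\mu}{\hbar\tau\lambda\lambda'}\Big)^2\lesssim\frac{\hbar\mu^2}{\tau^2}.
\]
There are $O(\ell^2)$ pieces. Their integral over $\tau\gtrsim\tau_0$ is $\lesssim\hbar\mu^2\ell^2/\tau_0=1$.
\end{proof}

\part{Beyond the Mean-Field Limit}

\section{Preliminary Inequalities}

The bound \eqref{eq:basic} loses too many powers of $n$ for a Gr\"onwall argument. For thin kernels, we show that the bounds one would have for bosonic pairs hold up to small errors.

In this section a kernel $Z$ is viewed as an operator on $L^2(\R^6)$, and $(\phi_j)$ is an orthonormal basis of that space. Note that $\sB(Z'Z^*)=\sum_jb^*(Z'\phi_j)\,b(Z\phi_j)$.

\begin{lem}\label{lem:row}
Suppose that both partial traces of $ZZ^*$ have operator norm at most $\varepsilon^2$. Then
\[
|\sB(ZZ^*)|_n\le\|Z\|_\flat^2\,n+2\varepsilon^2n^2 .
\]
If $Z$ is thin, this applies with $\varepsilon^2\lesssim\hbar$ to $Z$, to its adjoint and to its transpose.
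\end{lem}

\begin{proof}
Put $\xi_j=Z\phi_j$ and $b_j=b(\xi_j)$. It suffices to treat finitely many $j$. The hypothesis says that $\sum\xi_j\xi_j^*\le\varepsilon^2$ and $\sum\xi_j^*\xi_j\le\varepsilon^2$.

Let $r_n=|\sum b_j^*b_j|_n$. By duality, $r_n$ is the supremum of $\|\sum b_j^*\Phi_j\|^2$ over families with $\sum\|\Phi_j\|^2=1$ and at most $n-2$ particles. By \eqref{eq:CCR},
\begin{align*}
\Big\|\sum b_j^*\Phi_j\Big\|^2={}&\sum_{i,j}\ip{\xi_i,\xi_j}\ip{\Phi_i,\Phi_j}+\sum_{i,j}\ip{b_j\Phi_i,b_i\Phi_j}\\
&-\sum_{i,j}\ip{\Phi_i,\big(\dG_l(\xi_j\xi_i^*)+\dG_r(\xi_i^*\xi_j)\big)\Phi_j}.
\end{align*}
The first sum is at most $\|Z\|_\flat^2$. The second is at most $\sum_{i,j}\|b_j\Phi_i\|^2\le r_{n-2}$.

In the third sum, write $\ip{\Phi_i,\dG_l(\xi_j\xi_i^*)\Phi_j}=\int\ip{(\xi_j^*a)_y\Phi_i,(\xi_i^*a)_y\Phi_j}\dd y$. By the Cauchy--Schwarz inequality, these terms add up to at most $\sum_{i,j}\ip{\Phi_i,\dG_l(\xi_j\xi_j^*)\Phi_i}\le\varepsilon^2n$ in modulus. The terms with $\dG_r$ are treated in the same way.

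Thus $r_n\le r_{n-2}+\|Z\|_\flat^2+2\varepsilon^2n$, with $r_0=r_1=0$, and the bound follows. Finally, the norms of the two partial traces are the squared norms of the splittings that isolate $x_1$ and $y_1$.
\end{proof}

\begin{lem}\label{lem:boson}
Let $Z$ and $Z'$ be thin. Then
\begin{align}
|\sB(Z)|_n&\lesssim\|Z\|_\flat\,n+\hbar^{1/4}n^2,\label{eq:B}\\
\big|[\sQ(Z'),\sQ^*(Z)]-\iip{Z',Z}\big|_n&\lesssim\|Z'\|_\flat\|Z\|_\flat\,n+\hbar^{1/2}n^3,\label{eq:QQ}\\
|\sQ(Z)|_n+|\sQ^*(Z)|_n&\lesssim\|Z\|_2\sqrt n+\|Z\|_\flat\,n+\hbar^{1/4}n^2,\label{eq:Q}\\
\big|[\sB(Z'),\sQ^*(Z)]\big|_n&\lesssim\|Z'\|_\flat\big(\|Z\|_2\sqrt n+\|Z\|_\flat\,n\big)+\hbar^{1/2}(1+\|Z\|_2)\,n^3.\label{eq:BQ}
\end{align}
Inequality \eqref{eq:BQ} also holds with $Z$ and $Z'$ exchanged on its right-hand side.
\end{lem}

\begin{proof}
We use repeatedly the Cauchy--Schwarz inequality $|\sB(Z'Z^*)|_n^2\le|\sB(Z'Z'^*)|_n\,|\sB(ZZ^*)|_n$.

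For \eqref{eq:B}, let $P=\mathbf 1(Z^*Z>\hbar^{1/2})$. By \eqref{eq:basic}, $|\sB(Z(1-P))|_n\lesssim\hbar^{1/4}n^2$. Since $P\le\hbar^{-1/2}Z^*Z$, Lemma~\ref{lem:row} applies to $P$ with $\varepsilon^2\lesssim\hbar^{1/2}$. Hence
\[
|\sB(ZP)|_n\lesssim(\|Z\|_\flat\sqrt n+\hbar^{1/2}n)(\sqrt n+\hbar^{1/4}n),
\]
which gives \eqref{eq:B}.

For \eqref{eq:QQ}, Wick's theorem writes the operator on the left as a sum of contractions of one, two or three legs of $Z$ with as many legs of $Z'$. Each term is a normal-ordered monomial whose kernel is the product of a splitting of $Z$ with the adjoint of a splitting of $Z'$. If one of these splittings is mixed or isolates a leg, \eqref{eq:basic} bounds the term by $C\hbar^{1/2}n^3$. The other terms are of the form $\sB(ZZ'^*)$, up to transpositions of $Z$ and $Z'$. Lemma~\ref{lem:row} applies to them.

For \eqref{eq:Q}, write $\sQ=\sQ(Z)$. We have
\[
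|\sQ|_{n+4}^2=|\sQ^*|_n^2\le|\sQ|_n^2+|[\sQ,\sQ^*]|_n .
\]
We conclude by induction on $n$, using \eqref{eq:QQ} and $\iip{Z,Z}\le4\|Z\|_2^2$.

For \eqref{eq:BQ}, there are three kinds of terms. A single contraction gives a kernel from one leg to five legs. It is the composition of two splittings that isolate one leg, so its norm is $\lesssim\hbar$. A double contraction with a mixed pair of legs of $Z$ gives a four-leg kernel with $L^2$ norm $\lesssim\hbar\|Z'\|_2\lesssim\hbar^{1/2}$. Both kinds are bounded by \eqref{eq:basic}.

The remaining terms have the form $\sum_jb^*(\xi_j')b^*(\xi_j)$. Here $\xi_j'=Z'\phi_j$, and $\xi_j$ is the image of $\bar\phi_j$ under $Z$ or its transpose. If $\Psi$ has at most $n$ particles, then
\[
\Big\|\sum_jb^*(\xi_j')b^*(\xi_j)\Psi\Big\|^2\le|\sB(Z'Z'^*)|_{n+4}\sum_j\|b^*(\xi_j)\Psi\|^2 .
\]
By \eqref{eq:CCR}, $\|b^*(\xi_j)\Psi\|^2\le\|\xi_j\|_2^2\|\Psi\|^2+\|b(\xi_j)\Psi\|^2$. Lemma~\ref{lem:row} now gives \eqref{eq:BQ}. The operators $b^*$ commute with each other, so the roles of $Z$ and $Z'$ can be exchanged in this last step.
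\end{proof}

\section{The Fluctuation Dynamics}

\subsection{The Generator}
Let $\sG_0=\hbar^{-1}(\dG_l(H_t)-\dG_r(H_t))$. The evolution generated by $\sG_0$ sends $b^*(\xi)$ to $b^*(U\xi U^*)$, so it conjugates $\sR_0$ to $\sR_t$. Therefore
\[
i\partial_t\sU_t=(\sG_0+\sG)\,\sU_t,\qquad\sG=\sR_t^*\big(\hbar^{-1}(\mathsf H_l-\mathsf H_r)-\sG_0\big)\sR_t .
\]
By Wick's theorem and \eqref{eq:exch},
\begin{equation}\label{eq:G}
\sG=\frac{\sX(W)-\sX_r(W)}\hbar+\frac1{2N\hbar}\int\hat K\,\big(\wick{\sX(e_k)\sX(e_{-k})}-\wick{\sX_r(e_k)\sX_r(e_{-k})}\big)\dk .
\end{equation}
Here $W$ is the Hartree--Fock potential of $\omega_t$ minus $V_t$. Lemma~\ref{lem:reg}(iii) gives
\begin{equation}\label{eq:W}
W=\hbar^2\Op W_2+O(\hbar^4)\ \text{ in }\Op(C_b^\infty),\qquad W_2=K*\rho[\omega_2]-\Sigma[f].
\end{equation}

\begin{lem}\label{lem:G}
Let $\tilde q$ be the kernel $q$ with the legs $x_2$ and $y_2$ exchanged. Then
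\[
\sG=\sQ^*(q)+\sQ(q)+\sB(\tilde q)+\sB(\tilde q)^*+\sD+\sE,\qquad|\sE|_n\lesssim\hbar^{1/2}n^2 ,
\]
where
\[
\sD=\frac1{2N\hbar}\int\hat K\,\wick{\dG_l(ue_ku)\dG_l(ue_{-k}u)-\dG_r(ue_ku)\dG_r(ue_{-k}u)}\dk
\]
commutes with $\cN$.
\end{lem}

\begin{proof}
We insert \eqref{eq:X} into \eqref{eq:G}. Put $\alpha_k=ue_kv$ and $\alpha_k'=ve_ku$. The terms with four creation operators involve $\alpha_k\otimes\alpha_{-k}-\alpha_k'\otimes\alpha_{-k}'$. Since $\hat K$ is even and the $b^*$ commute, this can be replaced by $(\alpha_k-\alpha_k')\otimes(\alpha_{-k}+\alpha_{-k}')$. These terms therefore add up to $\sQ^*(q)$. The same algebra turns the terms of the form $b^*b$ into $\sB(\tilde q)+\sB(\tilde q)^*$.

The terms with one factor $\dG$ and one factor $b$ or $b^*$ are $O(\hbar^{1/2}n^2)$, by \eqref{eq:basic} and the second part of Lemma~\ref{lem:graph}. The terms with two factors $\dG$ and at least one $v$ are $O(\hbar n^2)$, by the first part of that lemma. The remaining quartic terms form $\sD$.

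In the first term of \eqref{eq:G}, the number-conserving part is $O(\hbar n)$. Its pair-creating part has kernel $\hbar^{-1}(u[W,v]-v[W,u])$. By \eqref{eq:W}, the Hilbert--Schmidt norm of this kernel is $\lesssim\hbar^2\sqrt N\simeq\hbar^{1/2}$.
\end{proof}

\begin{prop}\label{prop:comm}
For every corrector $S$,
\begin{align}
|\sQ(S)|_n+|\sQ^*(S)|_n&\lesssim\sqrt{\ell n}+\frac nL+\hbar^{1/5}n^5,\label{eq:S1}\\
\big|[\sG,\sQ^*(S)]-\iip{q,S}\big|_n&\lesssim\frac{\ell+n}L+\hbar^{1/5}n^5.\label{eq:S2}
\end{align}
\end{prop}

\begin{proof}
The first bound follows from \eqref{eq:Q} and Lemma~\ref{lem:corr}. For the second, we go through the terms of Lemma~\ref{lem:G}.

The operator $\sQ^*(q)$ commutes with $\sQ^*(S)$, and $\sQ(q)$ is handled by \eqref{eq:QQ}.

Next, split $\tilde q=\tilde q[\eta_L]+\tilde q[1-\eta_L]$. By Lemma~\ref{lem:two}, both parts are thin, with $\|\tilde q[\eta_L]\|_2\lesssim\sqrt L$ and $\|\tilde q[1-\eta_L]\|_\flat\lesssim1/L$. We apply \eqref{eq:BQ} to the second part and the exchanged version of \eqref{eq:BQ} to the first. The main terms are $\lesssim(\sqrt{\ell n}+\sqrt{Ln}+n)/L\lesssim(\ell+n)/L$. The adjoint term is treated in the same way.

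For $\sE$ we bound the two products separately, which gives $C\hbar^{1/2}\sqrt\ell\,n^4$.

Every term of $[\sD,\sQ^*(S)]$ contains the factor $(N\hbar)^{-1}K(x-y)$, with $x$ a leg of $S$ to which $u$ or its transpose has been applied. By Hardy's inequality in $x$, its kernel has norm $\lesssim(N\hbar^2)^{-1}\|\ip\pp S\|_2\lesssim\hbar^{3/8}$. By \eqref{eq:basic}, it contributes $O(\hbar^{3/8}n^3)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:N}}
Write $\Psi_t=\sU_t\Psi^\init$ and $\ip{\mathsf T}=\ip{\Psi_t,\mathsf T\Psi_t}$. Set $D_0=\partial_t+i[\sG_0,\cdot]$ and $D=D_0+i[\sG,\cdot]$, so that $\frac{\mathrm d}{\mathrm dt}\ip{\mathsf T}=\ip{D\mathsf T}$.

\step{1. A rough bound}
By \eqref{eq:X}, the operators $\sR\,\cN\sR^*-\cN$ and $\sR^*\cN\sR-\cN$ are sums of a scalar $O(N)$ and of quadratic operators whose kernels have trace norm $O(N)$. So they have norm $O(N)$, and they change $\cN$ by at most $2$. Since $\mathsf H_l-\mathsf H_r$ commutes with $\cN$, it follows that
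\begin{equation}\label{eq:rough}
\|\cN^r\Psi_t\|\lesssim N^r\quad\text{for every }r .
\end{equation}

\step{2. The corrected number operator}
Let $m=1000\,r$ and $M=\hbar^{-1/50}$. Let $L$ and $C_1$ be large constants, to be fixed below. Define
\[
S_t=-i\int_0^t\cU_{t,s}\,q_s[\eta_\Lambda-\eta_L]\dd s,\qquad\sS=\sQ^*(S_t)\,\mathbf 1(\cN\le M^2),
\]
\[
\sN=\cN+C_1\ell,\qquad\sA=\sN+4\iip{S_t,S_t}-4(\sS+\sS^*).
\]
By \eqref{eq:S1}, $|\sA-\sN|_n\le C(C_1^{-1/2}+L^{-1})(n+C_1\ell)$. Expand $\sA^j$ in powers of $\sA-\sN$. For $C_1$ and $L$ large enough, depending on $m$, we obtain
\begin{equation}\label{eq:equiv}
\sA\ge\tfrac12\sN,\qquad\tfrac12\|\sN^j\Phi\|\le\|\sA^j\Phi\|\le2\|\sN^j\Phi\|\quad(0\le j\le m).
\end{equation}

We claim that
\begin{equation}\label{eq:DA}
|D\sA|_n\lesssim(n+\ell)\big(1+(n/M)^{60}\big).
\end{equation}
Suppose first that $n\le M^2-8$. Then the cutoff in $\sS$ plays no role, and $\hbar^{1/5}n^5\le1$. Put $q'=q[\eta_\Lambda-\eta_L]$ and $q''=q-q'$. We have
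\begin{gather*}
D\cN=4i\big(\sQ(q)-\sQ^*(q)\big)+i[\sE,\cN],\\
D_0\sQ^*(S)=-i\sQ^*(q'),\qquad\tfrac{\mathrm d}{\mathrm dt}\iip{S,S}=2\im\iip{S,q'}.
\end{gather*}
By \eqref{eq:S2}, $-4i[\sG,\sQ^*(S)+\sQ(S)]=-8\im\iip{S,q}+O(n+\ell)$. All the terms that contain $q'$ cancel, and we are left with
\[
D\sA=4i\big(\sQ(q'')-\sQ^*(q'')\big)-8\im\iip{S,q''}+O(n+\ell).
\]
Now $q''=q[\eta_L]+q[1-\eta_\Lambda]$ is thin, and $\|q''\|_2\lesssim\sqrt L+\hbar^{-1}\Lambda^{-1/2}\lesssim1$. So \eqref{eq:Q} gives \eqref{eq:DA} in this case.

Suppose next that $n>M^2-8$. The operators $\sG_0$ and $\sD$ commute with the cutoff, and $[\sD,\sQ^*(S)]$ was bounded above. For all other terms we use \eqref{eq:basic}. This gives $|D\sA|_n\lesssim\hbar^{-1}n^4\lesssim n^{29}\lesssim(n/M)^{58}$, and the claim is proved.

\step{3. The Gr\"onwall argument}
Let $\sJ=(1+(\sA/M)^m)^{-1}$ and $\Phi=\sJ\Psi_t$. The resolvent identity gives
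\[
\frac{\mathrm d}{\mathrm dt}\ip{1-\sJ}=M^{-m}\sum_{j=0}^{m-1}\ip{\Phi,\sA^j(D\sA)\sA^{m-1-j}\Phi}.
\]
Each operator in the sum changes $\cN$ by a bounded amount. By \eqref{eq:DA} and \eqref{eq:equiv}, the right-hand side is
\[
\lesssim M^{-m}\big(\|\sN^{m/2}\Phi\|^2+M^{-60}\|\sN^{m/2+30}\Phi\|^2\big)\lesssim\big\langle\sJ^2(\sA/M)^m\big(1+(\sA/M)^{60}\big)\big\rangle\le2\ip{1-\sJ}.
\]
At time $0$ we have $\sA=\sN$, so $\ip{1-\sJ}\lesssim(\ell/M)^m$. By Gr\"onwall's lemma, the same bound holds on $[0,T]$. It follows that
\[
\ip{\sA^m\mathbf 1(\sA\le M)}\lesssim\ell^m,\qquad\ip{\mathbf 1(\sA>M)}\lesssim(\ell/M)^m .
\]
With \eqref{eq:rough} and \eqref{eq:equiv}, we get $\ip{\sA^{2r}}\lesssim\ell^{2r}+(\ell/M)^{m/2}N^{2r}$. The last term is bounded, because $M^{-m/2}=\hbar^{10r}$. One more use of \eqref{eq:equiv} concludes the proof.\qed

\section{Evolution of Observables}

\subsection{The Adjoint Equation}
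Choose two smooth real functions $\vartheta_s$ and $\chi_s$, both transported by the flow of $H_s$, as follows. The function $\vartheta_s$ vanishes near $\supp f_s$, and $1-\vartheta_s$ has compact support. The function $\chi_s$ has compact support and equals $1$ near $\supp(1-\vartheta_s)$. Given $\psi\in C_b^\infty$ and a time $t$, let $\varphi$ solve
\begin{equation}\label{eq:adj}
\partial_s\varphi+\{H_s,\varphi\}+\chi_s\,K*\rho[\{\varphi,f_s\}]=0,\qquad\varphi_t=\chi_t\psi .
\end{equation}
We have $\rho[\{\varphi,f\}]=-\nabla_x\cdot\rho[\varphi\nabla_pf]$, so the last term in \eqref{eq:adj} is a bounded operator on each $C^m$. Iteration along characteristics gives a solution with $\supp\varphi_s\subset\supp\chi_s$ and $\|\varphi_s\|_{C^m}\lesssim\|\psi\|_{C^m}$ for all $m\ge0$. On $\supp f_s$ it coincides with the solution of \eqref{eq:adj0}. An integration by parts gives
\begin{equation}\label{eq:dual}
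\frac{\mathrm d}{\mathrm ds}\int\varphi\,\delta=\int\varphi\,(\partial_s+\cL_s)\delta\qquad\text{whenever }\supp\delta_s\subset\supp f_s .
\end{equation}

\begin{lem}\label{lem:Heis}
Let $O=\Op\varphi_s$ and $r=(1-\chi)\,K*\rho[\{\varphi,f\}]$. Then
\[
D\sX(O)=-N\hbar^2\int\varphi\,\{W_2,f\}+\sX(\Op r)+\sC[1]+\sE',\qquad|\sE'|_n\lesssim\hbar^{1/2}n,
\]
where
\[
\sC[w]=\frac1N\int w\hat K\,\wick{\sX\big(\tfrac i\hbar[e_k,O]\big)\sX(e_{-k})}\dk .
\]
If $\psi$ is real and $w$ is a standard cutoff, then
\begin{equation}\label{eq:C}
\sC[w]=\sQ^*(\fc[w])+\sQ(\fc[w])+\sB(\tilde\fc[w])+\sB(\tilde\fc[w])^*+\sE'',\qquad|\sE''|_n\lesssim\hbar^{1/2}n^2,
\end{equation}
where $\tilde\fc$ is a two-pair kernel with the legs $x_2$ and $y_2$ exchanged.
\end{lem}

\begin{proof}
We have $D_0\sX(O)=\sX(\partial_sO+\frac i\hbar[H,O])$. The fields $c$ do not contribute to the commutator with $\sR^*\dG_l(O)\sR$. So $i[\sG,\sX(O)]$ is the conjugate by $\sR$ of
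\[
\frac1N\int\hat K\,\big(\dG_l(O_k)\dG_l(e_{-k})-\dG_l(O_ke_{-k})\big)\dk-\dG_l\big(\tfrac i\hbar[V,O]\big),\qquad O_k=\tfrac i\hbar[e_k,O].
\]
Let $\sigma$ be the symbol of $\frac i\hbar[O,\omega]$. Applying \eqref{eq:Wick} and \eqref{eq:exch}, we find
\[
i[\sG,\sX(O)]=\Tr\big(\omega\,\tfrac i\hbar[W,O]\big)+\sX\Big(\tfrac i\hbar[W,O]+K*\rho[\sigma]-\hbar^2\Op\Sigma[\sigma]\Big)+\sC[1].
\]
By \eqref{eq:W}, the trace equals $N\hbar^2\int f\{W_2,\varphi\}+O(N\hbar^4)$, and $\int f\{W_2,\varphi\}=-\int\varphi\{W_2,f\}$. Moreover, $\sigma=\{\varphi,f\}+O(\hbar^2)$ in $\cS$. By \eqref{eq:adj}, the arguments of $\sX$ add up to $\Op r+O(\hbar^2)$. The error contributes $O(\hbar^2\sqrt N\,n)=O(\hbar^{1/2}n)$.

Formula \eqref{eq:C} follows from Lemma~\ref{lem:graph}, as in the proof of Lemma~\ref{lem:G}. No analogue of $\sD$ appears, because every term contains the factor $O\in\cA^\cS$.
\end{proof}

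The function $r$ lives away from the support of $f$. Let $r\in C_b^\infty$ be any function supported in $\supp\vartheta_s$. By Lemma~\ref{lem:reg}(iii) and (W2), the operators $\Op(r)v$ and $v\Op(r)$ have Hilbert--Schmidt norm $\lesssim\hbar^2\sqrt N$. Since $1-u=v^2(1+u)^{-1}$, Formula \eqref{eq:X} yields
\begin{equation}\label{eq:out}
|\sX(\Op r)-\dG_l(\Op r)|_n\lesssim\hbar^{1/2}n .
\end{equation}

\subsection{Linearization}

\begin{prop}\label{prop:lin}
There is $m$ such that, for every admissible $\Psi^\init$, every $\psi\in C_b^\infty$ and every $t\le T$,
\begin{gather}
\big\|\big(\sU_t^*\,\sX_t(\Op\psi)\,\sU_t-\sX_0(\Op\varphi_0)\big)\Psi^\init\big\|\lesssim\hbar^{-1}\|\psi\|_{C^m},\label{eq:lin}\\
\|\sX_t(\Op\psi)\,\sU_t\Omega\|\lesssim\sqrt N\,\|\psi\|_{L^\infty}+\hbar^{-1}\|\psi\|_{C^m}.\label{eq:var}
\end{gather}
\end{prop}

\begin{proof}
By linearity we may take $\psi$ real. All the bounds used below involve finitely many derivatives of $\psi$.

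We integrate $\frac{\mathrm d}{\mathrm ds}\sU_s^*\sX_s(\Op\varphi_s)\sU_s=\sU_s^*(D\sX)\sU_s$, and we use Lemma~\ref{lem:Heis} and Theorem~\ref{thm:N}. The scalar term is $O(N\hbar^2)=O(\hbar^{-1})$. By \eqref{eq:C} and \eqref{eq:basic}, $|\sC[1]|_n\lesssim\hbar^{-1/2}n^2$, so this term contributes $O(\hbar^{-1/2}\ell^2)$. By \eqref{eq:out}, the operators $\sX(\Op r)$ and $\sX_t(\Op((1-\chi_t)\psi))$ contribute $O(\ell)$. This proves \eqref{eq:lin}.

Inequality \eqref{eq:var} follows from \eqref{eq:lin}, from (W1), and from $\|\sX_0(O)\Omega\|=\|uOv\|_2\le\sqrt N\|O\|$.
\end{proof}

\subsection{The Collision Term}
From now on, $\ip{\cdot}$ denotes the expectation in $\sU_s\Omega$.

\begin{prop}\label{prop:coll}
For real $\psi$ and $t\le T_0$,
\[
\int_0^t\ip{\sC[1]}\dd s=\ell\int_0^t\!\!\int\varphi_s\,Q_L(f_s)\dd s+O(\ell^{2/3}).
\]
\end{prop}

\begin{proof}
Take $L=\ell^{1/3}$ and write $\sC[1]=\sC[\eta_L]+\sC[1-\eta_L]$.

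\step{1. Low frequencies}
The operator $O_k=\frac i\hbar[e_k,O]$ has symbol
\[
\tfrac i\hbar\,e^{ik\cdot x}\big(\varphi(x,p-\tfrac{\hbar k}2)-\varphi(x,p+\tfrac{\hbar k}2)\big).
\]
This symbol is $O(|k|)$ in $L^\infty$ and $O(|k|(1+|k|)^m)$ in $C^m$, and $O_k^*=O_{-k}$. For $|k|\le2L$, \eqref{eq:var} gives $|\ip{\sX(O_k)\sX(e_{-k})}|\lesssim N|k|$. The other terms in \eqref{eq:Wick} obey the same bound, by Theorem~\ref{thm:N}. Hence
\[
|\ip{\sC[\eta_L]}|\lesssim\int_{|k|\le2L}|k|^{-1}\dd k\lesssim L^2 .
\]

\step{2. High frequencies}
We use \eqref{eq:C} with $w=1-\eta_L$. Since $\|\tilde\fc[w]\|_\flat\lesssim1/L$, Inequality \eqref{eq:B} and Theorem~\ref{thm:N} bound the expectations of the terms $\sB$ by $C\ell/L$. The expectation of $\sE''$ is $o(1)$. So is that of $\sQ^*(\fc[1-\eta_\Lambda])$, because $\|\fc[1-\eta_\Lambda]\|_2\lesssim\hbar^{1/4}$.

It remains to compute $2\operatorname{Re}\int_0^t\ip{\sQ^*(\fc_s)}\dd s$, where $\fc_s=\fc_s[\eta_\Lambda-\eta_L]$. We introduce the backward corrector
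\[
S_s=\int_s^t\cU_{s,s'}\,\fc_{s'}\dd s',\qquad\text{which satisfies}\quad D_0\sQ^*(S_s)=-\sQ^*(\fc_s).
\]
The expectation $\ip{\sQ^*(S_s)}$ vanishes at $s=t$ because $S_t=0$. It vanishes at $s=0$ because the state is then the vacuum. By \eqref{eq:S2} and Theorem~\ref{thm:N},
\[
\int_0^t\ip{\sQ^*(\fc_s)}\dd s=i\int_0^t\ip{[\sG,\sQ^*(S_s)]}\dd s=i\int_0^t\iip{q_s,S_s}\dd s+O(\ell/L).
\]
Twice the real part of the main term is the left-hand side of Proposition~\ref{prop:log}. The total error is $\lesssim L^2+\ell/L+(\log\ell)^2\lesssim\ell^{2/3}$.
\end{proof}

\section{Proofs of Theorem \ref{thm:Landau} and Theorem \ref{thm:CLT}}

\begin{proof}[Proof of Theorem~\ref{thm:Landau}]
We may take $\psi$ real. We integrate the expectation of the identity in Lemma~\ref{lem:Heis}, and we use $\ip{\Omega,\sX_0(O)\Omega}=0$ and Proposition~\ref{prop:coll}. For $t\le T_0$ this gives
\begin{equation}\label{eq:main}
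\ip{\sX_t(\Op\varphi_t)}=\int_0^t\!\!\int\varphi_s\big(\ell\,Q_L(f)-N\hbar^2\{W_2,f\}\big)\dd s+\int_0^t\ip{\sX(\Op r)}\dd s+O(\ell^{2/3}).
\end{equation}

We first show that few particles leave the support of $f$. The function $\varphi_s=1-\vartheta_s^2$ solves \eqref{eq:adj} with $r=0$, since it equals $1$ near $\supp f_s$. For this function the first integral in \eqref{eq:main} vanishes, because its other factor is a divergence supported in $\supp f_s$. Moreover, $\ip{\sX(1)}=0$, because the number of particles is conserved. Hence $\ip{\sX(\Op\vartheta^2)}=O(\ell^{2/3})$ on $[0,T_0]$. By \eqref{eq:out}, (W2) and Theorem~\ref{thm:N},
\[
\ip{\dG_l((\Op\vartheta)^2)}\lesssim\ell^{2/3}.
\]

Now let $r\in C_b^\infty$ be real and supported in $\supp(1-\chi)$, where $\vartheta=1$. Then $\Op r=\Op\vartheta\,\Op r\,\Op\vartheta+O(\hbar)$, so $\pm\Op r\le C(\Op\vartheta)^2+C\hbar$. Using \eqref{eq:out} again, we get
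\[
|\ip{\sX(\Op r)}|\lesssim\ell^{2/3}.
\]
This controls the second integral in \eqref{eq:main}. It also controls $\ip{\sX_t(\Op((1-\chi_t)\psi))}$.

By \eqref{eq:f2} and \eqref{eq:W}, the function $f_2-\omega_2$ vanishes at time $0$ and solves $(\partial_t+\cL_t)(f_2-\omega_2)=-\{W_2,f\}$. Applying \eqref{eq:dual} to $f_2-\omega_2$ and to $f_L$, we turn \eqref{eq:main} into
\[
\ip{\sX_t(\Op\psi)}=\int\psi\,\big(\ell f_L+N\hbar^2(f_2-\omega_2)\big)(t)+O(\ell^{2/3}).
\]
By Lemma~\ref{lem:reg}(iii), $\Tr(\omega_t\Op\psi)=N\int\psi(f+\hbar^2\omega_2)+O(\hbar)$. We insert both formulas into \eqref{eq:repr} and divide by $N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:CLT}]
Let $O_i=\Op\varphi_{i,0}$, where $\varphi_{i,s}$ solves \eqref{eq:adj} with data $\psi_i$ at time $t_i$. Set
\[
\mathsf Y_i=N^{-1/2}\,\sU_{t_i}^*\sX_{t_i}(\Op\psi_i)\,\sU_{t_i},\qquad\mathsf Y_i^0=N^{-1/2}\,\sX_0(O_i).
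\]
We have $N^{-1/2}(\Tr(\omega_t\Op\psi)-N\int\psi f_t)=O(\hbar^{1/2})$. So the quantity to be computed is $\ip{\Omega,\prod_ie^{i\mathsf Y_i}\Omega}+O(\hbar^{1/2})$.

Since $|\mathsf Y_i^0|_n\lesssim n$ and $\mathsf Y_i^0$ changes $\cN$ by at most $2$, Gr\"onwall's lemma shows that $e^{i\sigma\mathsf Y_i^0}$ preserves admissibility for $|\sigma|\le1$. For admissible $\Psi$, Duhamel's formula and \eqref{eq:lin} give
\[
\big\|(e^{i\mathsf Y_i}-e^{i\mathsf Y_i^0})\Psi\big\|\le\int_0^1\big\|(\mathsf Y_i-\mathsf Y_i^0)\,e^{i\sigma\mathsf Y_i^0}\Psi\big\|\dd\sigma\lesssim N^{-1/2}\hbar^{-1}\simeq\hbar^{1/2}.
\]
We can thus replace each $\mathsf Y_i$ by $\mathsf Y_i^0$, one at a time and starting from the right.

The initial state is quasi-free. With $P=\prod_ie^{iO_i/\sqrt N}$, this gives \cite{DG}
\[
\Big\langle\Omega,\prod_ie^{i\mathsf Y_i^0}\,\Omega\Big\rangle=\exp\Big(-iN^{-1/2}\sum_i\Tr(\omega^\init O_i)\Big)\det\big(1+\omega^\init(P-1)\big).
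\]
Since $\|P-1\|\lesssim N^{-1/2}$ and $\Tr\omega^\init=N$, the logarithm of the determinant equals
\[
\Tr\big(\omega^\init(P-1)\big)-\tfrac12\Tr\big((\omega^\init(P-1))^2\big)+O(N^{-1/2}).
\]
We expand $P$ to second order. The linear term cancels the prefactor. By (W1) and (W2), the quadratic terms add up to
\[
-\frac12\int f^\init(1-f^\init)\Big(\sum_i\varphi_{i,0}\Big)^2+O(\hbar).
\]
Finally, $\varphi_{i,0}=\psi_i^{(t_i)}$ on $\supp f^\init$, and $\hbar^{1/2}\simeq N^{-1/6}$.
\end{proof}

\appendix
\section{Domains}\label{app}

In this appendix $\hbar$ is fixed. Let $\mathsf K=\dG_l(-\Delta)+\dG_r(-\Delta)$, and let $\cD$ be the intersection over $r$ of the domains of $\cN^r(1+\mathsf K)$.

By Hardy's inequality, $\mathsf H_N$ is self-adjoint on $H^2$ in each $n$-particle sector. Its graph norm is equivalent to that of the kinetic energy, with constants polynomial in $n$. Hence the groups generated by $\mathsf H_l$ and $\mathsf H_r$ preserve $\cD$, and they are strongly differentiable on it. The same holds for the evolution generated by $\sG_0$, because $V_t\in C_b^\infty$.

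The operators $\theta_t$, $v_t$ and $1-u_t$ have Schwartz kernels. Conjugation by $\sR_t$ therefore changes $\mathsf K$ and $\cN$ by quadratic operators with trace-class kernels, and $\sR_t$ preserves $\cD$. For the same reason, $e^{i\sigma\sX_0(O)}$ preserves $\cD$ when $O\in\cA^\cS$ is self-adjoint.

Correctors have all their derivatives in $L^2$, thanks to the cutoff at $\Lambda$. So $\sQ(S)$ and $\sQ^*(S)$ preserve $\cD$. The operator $\sA-\sN$ is a scalar plus a bounded operator that acts on finitely many sectors and has a bounded commutator with $\mathsf K$. Hence $\sA$ is self-adjoint on the domain of $\cN$, and $\sJ$ preserves $\cD$.

All the time derivatives and operator identities of Part~3 are understood on $\cD$. Normal-ordered integrals over $k$ stand for the corresponding expressions in position space, with the potential $K_w(x-y)$.

\end{document}
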